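\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}[section]
\newtheorem{conj}{Conjecture}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{Unipotent orbits at prime times}
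\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a standard quantitative form of the Hardy--Littlewood prime tuples conjecture implies Margulis' conjecture that Ratner's equidistribution theorem holds along the primes. The result covers every connected Lie group, every lattice, every unipotent element and every starting point. It comes from a conditional prime number theorem for all sequences of polynomial complexity. On compact quotients of $SL_2(\R)$, we show that the qualitative prime tuples conjecture already makes every horocycle orbit dense at prime times.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and main results}
Let $G$ be a connected Lie group, let $\Gamma$ be a lattice in $G$, and put $X=G/\Gamma$. An element $u\in G$ is \emph{unipotent} if $\Ad u$ is a unipotent linear map. Ratner \cite{Ra} proved that every orbit $(u^nx)_{n\geq1}$ of such an element is equidistributed with respect to a homogeneous probability measure on its closure.

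Margulis conjectured that a dense orbit remains equidistributed when $n$ is restricted to the set $\PP$ of primes (see \cite[Question 16]{Go}). Sarnak and Ubis \cite[Section 1]{SU} expect the same for all orbits, once the congruence obstructions caused by a disconnected orbit closure are taken into account. The conjecture holds on tori by Vinogradov's estimates and on nilmanifolds by the work of Green and Tao \cite{GT}. Bourgain's ergodic theorem along the primes \cite{Bo} gives it for almost every point, but says nothing about a prescribed point.

Most of the later work concerns the horocycle flow, where $G=SL_2(\R)$. For $\Gamma=SL_2(\Z)$, Sarnak and Ubis \cite{SU} proved that every limit measure of a dense orbit at prime times is at most ten times the Haar measure. McAdam \cite{Mc} studied almost prime times, and Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} proved equidistribution at products of two primes for certain arithmetic lattices. The result closest to ours is due to Kanigowski and Radziwi\l\l\ \cite[Theorem 2.2]{KR}. Assuming a quantitative form of the Hardy--Littlewood conjecture, they proved that non-periodic horocycle orbits on a \emph{non-compact} quotient are \emph{dense} at prime times. Their argument approximates the orbit by closed horocycles, which do not exist on a compact quotient.

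In this paper we deduce the whole of Margulis' conjecture from the Hardy--Littlewood conjecture \cite{HL}. Let $\HH$ be a set of $k$ integers, and let $v_p(\HH)$ be the number of classes modulo $p$ that it meets. We call $\HH$ \emph{admissible} if $v_p(\HH)<p$ for all primes $p$, and we put
\[
\Sing(\HH)=\prod_{p}\Big(1-\frac{v_p(\HH)}{p}\Big)\Big(1-\frac1p\Big)^{-k}.
\]

\begin{conj}[Quantitative prime tuples conjecture]\label{HL}
For all $k\in\N$ and $A>0$,
\[
\#\{1\leq n\leq x: n+\HH\subset\PP\}=\Sing(\HH)\int_2^x\frac{dt}{(\log t)^k}+O_{k,A}\Big(\frac{x}{(\log x)^A}\Big),
\]
uniformly in $x\geq3$ and in all sets $\HH$ of $k$ integers contained in $[0,(\log x)^2]$.
\end{conj}

The estimate is trivial when $\HH$ is not admissible. Thus Conjecture \ref{HL} is a weak form of \cite[Conjecture 1.3]{Ku}, which asks for a power saving and lets $k$ grow with $x$.

Let $Y$ be the closure of $\{u^nx:n\in\Z\}$ and let $\lambda$ be its homogeneous probability measure. Then $Y$ has finitely many connected components $Y_j=u^jY_0$, $j\in\Z/s\Z$, where $x\in Y_0$ (Lemma \ref{components}). Let $\lambda_j$ be the normalized restriction of $\lambda$ to $Y_j$.

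\begin{thma}\label{mainA}
Assume Conjecture \ref{HL}. Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, $u\in G$ a unipotent element and $x\in G/\Gamma$. Then for every bounded continuous function $f$ on $G/\Gamma$,
\[
\lim_{N\to\infty}\frac{1}{\pi(N)}\sum_{p\leq N}f(u^px)=\frac{1}{\varphi(s)}\sum_{j\in(\Z/s\Z)^\times}\int f\,d\lambda_j .
\]
In particular, if the orbit of $x$ is dense, then $(u^px)_{p\in\PP}$ is equidistributed with respect to the Haar measure.
\end{thma}

We stress that the theorem is conditional. We do not prove Margulis' conjecture unconditionally, even for the horocycle flow.

Apart from Ratner's theorem, the proof uses only that nearby unipotent orbits diverge at most polynomially. By a \emph{system} we mean a homeomorphism $T$ of a compact metric space $(X,d)$. We say that it has \emph{polynomial complexity} if there is $C>0$ such that for each integer $H\geq2$ there is a set $X_H\subset X$ with
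\begin{equation}\label{spanning}
|X_H|\leq H^C\quad\text{and}\quad \min_{x'\in X_H}\ \max_{1\leq h\leq H}d(T^hx,T^hx')\leq \frac1H\quad\text{for all }x\in X.
\end{equation}
Examples are subshifts whose number of words grows at most polynomially, and diffeomorphisms of compact manifolds for which $\|DT^n\|$ grows at most polynomially. A system is \emph{totally uniquely ergodic} if $T^q$ is uniquely ergodic for every $q\in\N$.

\begin{thma}\label{mainB}
Assume Conjecture \ref{HL}. Let $(X,T)$ be a totally uniquely ergodic system of polynomial complexity, with invariant measure $\lambda$. Then for every $f\in C(X)$,
\[
\lim_{N\to\infty}\frac{1}{\pi(N)}\sum_{p\leq N}f(T^px)=\int f\,d\lambda\quad\text{uniformly in }x\in X.
\]
\end{thma}

Some restriction on the complexity is needed, as the examples of Pavlov \cite{Pa} show. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} proved an unconditional prime number theorem for uniquely ergodic analytic skew products on the $2$-torus, and showed that it can fail for continuous ones.

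If one asks only for density, then no asymptotic formula has to be assumed.

\begin{conj}[Qualitative prime tuples conjecture \cite{Di}]\label{Dickson}
For every finite admissible set $\HH$ there are infinitely many $n\in\N$ with $n+\HH\subset\PP$.
\end{conj}

\begin{thma}\label{mainC}
Let $(X,T)$ be a minimal, totally uniquely ergodic system of polynomial complexity.
\begin{enumerate}
\item Unconditionally, for every nonempty open set $U\subset X$ there is a finite admissible set $\HH\subset\N$ such that $X=\bigcup_{h\in\HH}T^{-h}U$.
\item If Conjecture \ref{Dickson} holds, then $\{T^px:p\in\PP\}$ is dense in $X$ for every $x\in X$.
\end{enumerate}
This applies to the time-one map of the horocycle flow on any compact quotient of $SL_2(\R)$.
\end{thma}

The passage from (1) to (2) is due to Huang, Shao, Xu and Ye \cite{HSXY}, who constructed such covers for totally minimal point-distal systems. In the non-compact case a finite cover is not available, and we do not know the answer to the following question.

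\begin{ques}
Does Conjecture \ref{Dickson} alone imply that every dense unipotent orbit is dense at prime times?
\end{ques}

\subsection{Ideas of the proofs}
The usual approach to sums over primes needs linear and bilinear estimates for the sequence $F(n)=f(u^nx)$ in long ranges. We use no rate of equidistribution at all. The blocks $(F(n+1),\ldots,F(n+H))$ lie, up to a small error, in a list of $H^C$ vectors. So it suffices to show that a random block of the primes correlates with any one \emph{fixed} vector with probability much smaller than $H^{-C}$, and this follows from a bound for one high moment. The same union bound underlies the proof that Chowla's conjecture implies Sarnak's conjecture (see \cite{Sa,AKLR}).

For the primes there are two further difficulties. First, the primes do correlate with some vectors, because of their bias modulo small $q$. We therefore subtract Heath-Brown's approximant $\Lambda_R$ \cite{HB}, which records this bias for $q\leq R$, and we bound the remainder by the method of Montgomery and Vaughan \cite{MV}. Montgomery and Soundararajan \cite{MS} combined that method with the Hardy--Littlewood conjecture to count primes in short intervals, which is the case of a constant vector. Conjecture \ref{HL} does not mention residue classes, so we recover $\Lambda_R$ from the Fourier coefficients of the block itself.

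Second, the primes are sparse. This forces $H$ and $R$ to be powers of $\log N$, whereas Ratner's theorem handles only fixed moduli. We close the gap by repeating the union bound for each dyadic range $Q<q\leq 2Q$, with blocks of length $Q^2$. The errors are $O(Q^{-1/4})$ and can be summed. This step is unconditional. Together with a random choice of $\HH$, it also gives Theorem \ref{mainC}.

\section{Preliminaries}

The letter $p$ always denotes a prime, $\mu$ is the M\"obius function, $\varphi$ is Euler's function, and $e(t)=e^{2\pi it}$. We write $\E_{n\in I}$ for the average over the integers of an interval $I$, and $\|Z\|_m=(\E|Z|^m)^{1/m}$ for a random variable $Z$. For $c,v\in\CC^H$ and $\alpha\in\R/\Z$, put
\[
\langle c,v\rangle=\frac1H\sum_{h=1}^Hc_hv_h,\qquad |c|_2=\Big(\frac1H\sum_{h=1}^H|c_h|^2\Big)^{1/2},\qquad \widehat c(\alpha)=\frac1H\sum_{h=1}^Hc_he(\alpha h),
\]
and $|c|_\infty=\max_h|c_h|$. For a sequence $g$, the block $(g(n+1),\ldots,g(n+H))$ is denoted by $g(n+\cdot)$.

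\subsection{Sequences of polynomial complexity}

\begin{defn}
A sequence $F:\Z\to\CC$ has \emph{complexity exponent} $C>0$ if $|F|\leq 1$ and, for every integer $H\geq2$, there is a set $\D_H$ of at most $H^C$ vectors $c\in\CC^H$ with $|c|_\infty\leq1$ such that
\[
\min_{c\in\D_H}|F(n+\cdot)-c|_\infty\leq 1/H\quad\text{for all }n\in\Z.
\]
\end{defn}

If a system satisfies \eqref{spanning} and $f$ is $1$-Lipschitz with $|f|\leq1$, then $n\mapsto f(T^nx)$ has complexity exponent $C$ for every $x$.

\begin{lem}\label{blocks}
Let $F$ have complexity exponent $C$, and let $M$, $N\geq1$ and $H\geq2$ be integers. Put $I=(M,M+N]$. If $|g|\leq B$ on $(M,M+N+H]$, then
\begin{equation}\label{eq-blocks}
\big|\E_{n\in I}F(n)g(n)\big|\leq\E_{n\in I}\max_{c\in\D_H}|\langle c,g(n+\cdot)\rangle|+\frac BH+\frac{2BH}{N}.
\end{equation}
Moreover, for any random variables $Z_c$, $c\in\D_H$, and any $r\in\N$,
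\begin{equation}\label{eq-union}
\E\max_{c\in\D_H}|Z_c|\leq H^{C/(2r)}\max_{c\in\D_H}\|Z_c\|_{2r}.
\end{equation}
\end{lem}

\begin{proof}
Shifting $I$ by $h\in[1,H]$ changes the average of $Fg$ by at most $2BH/N$. Hence this average is within $2BH/N$ of $\E_{n\in I}\langle F(n+\cdot),g(n+\cdot)\rangle$. Replacing $F(n+\cdot)$ by a nearest element of $\D_H$ costs at most $B/H$, which gives \eqref{eq-blocks}. For \eqref{eq-union}, use H\"older's inequality and $\max_c|Z_c|^{2r}\leq\sum_c|Z_c|^{2r}$.
\end{proof}

\subsection{Unipotent translations}
In this subsection $G,\Gamma,u,x$ are as in Theorem \ref{mainA}, and $X=G/\Gamma$. We use Ratner's theorem for cyclic groups in the following form.

\begin{thm}[\cite{Ra}]\label{Ratner}
There is a closed subgroup $J\subset G$ containing $u$ such that the closure $Y$ of $\{u^nx:n\in\Z\}$ equals $Jx$ and carries a $J$-invariant probability measure $\lambda$. For every bounded continuous function $f$ on $X$, we have $\E_{n\in[1,N]}f(u^nx)\to\int f\,d\lambda$ as $N\to\infty$.
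\end{thm}

The next lemma is a standard consequence. A proof is included in Appendix \ref{app}.

\begin{lem}\label{components}
The set $Y$ has finitely many connected components, and they can be labelled $Y_j=u^jY_0$, $j\in\Z/s\Z$, with $x\in Y_0$. For every positive multiple $q$ of $s$ and every $a\in\Z$, the sequence $(u^{qn+a}x)_{n\geq1}$ is equidistributed with respect to the normalized restriction $\lambda_a$ of $\lambda$ to $Y_a$.
\end{lem}

Fix a right invariant Riemannian metric on $G$. It descends to $X$, and translation by $g\in G$ is then $\|\Ad g\|$-Lipschitz on $X$. Put $\ell=\dim G$. Since $\Ad u$ is unipotent,
\begin{equation}\label{divergence}
d(u^hv,u^hv')\ll(1+|h|)^{\ell}\,d(v,v')\quad\text{for all }v,v'\in X,\ h\in\Z.
\end{equation}
A fixed compact set $K\subset X$ has an $\epsilon$-dense subset of size $O(\epsilon^{-\ell})$ for $0<\epsilon<1$. Take $\epsilon$ to be a small constant multiple of $H^{-\ell-1}$. By \eqref{divergence}, we get a set $K_H$ of $O(H^{\ell(\ell+1)})$ points such that
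\begin{equation}\label{net}
\min_{v'\in K_H}\ \max_{|h|\leq H}d(u^hv,u^hv')\leq1/H\quad\text{for all }v\in K.
\end{equation}
In particular, $(X,u)$ has polynomial complexity when $X$ is compact. In general we have the following.

\begin{lem}\label{unip-complexity}
Let $f:X\to\CC$ be $1$-Lipschitz and compactly supported, with $|f|\leq1$. Then $F(n)=f(u^nx)$ has complexity exponent $C$ for some $C$.
\end{lem}

\begin{proof}
Let $K$ be the support of $f$. If the block $F(n+\cdot)$ is not zero, then $u^{n+j}x\in K$ for some $j\in[1,H]$. By \eqref{net}, the block is then within $1/H$ of $(f(u^{h-j}v'))_{1\leq h\leq H}$ for some $v'\in K_H$. Together with the zero vector, this gives at most $1+H|K_H|$ vectors. For suitable $C$, this number is at most $H^C$ for all $H\geq2$.
\end{proof}

\subsection{Periodic models of the primes}
For $q\in\N$, let
\[
\rho_q(n)=\frac{\mu(q)}{\varphi(q)}\sum_{a\in(\Z/q\Z)^\times}e(an/q),
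\]
and for $Q\in\N$ let $\Lambda_Q=\sum_{q\leq Q}\rho_q$. Then $|\rho_q|\leq1$, and $\rho_q(n)$ is multiplicative in $q$. Also $\rho_p(n)=-1$ if $p\mid n$, and $\rho_p(n)=1/(p-1)$ otherwise. Hence for every $s\in\N$,
\begin{equation}\label{sum-rho}
\sum_{q\mid s}\rho_q(n)=\frac{s}{\varphi(s)}1_{(n,s)=1}.
\end{equation}
For an integer $y\geq2$, put $P(y)=\prod_{p\leq y}p$ and
\[
\nu_y(n)=\sum_{q\mid P(y)}\rho_q(n)=\frac{P(y)}{\varphi(P(y))}1_{(n,P(y))=1}.
\]
We have $P(y)\leq4^y$ and $0\leq\nu_y\leq\prod_{2\leq m\leq y}\frac{m}{m-1}=y$. By Mertens' theorem, in fact $\nu_y\ll\log y$.

\begin{lem}\label{fixedQ}
Let $F$ be a bounded sequence, and let $\gamma$ be a sequence of period $s$. Suppose that $\E_{n\in[1,N]}F(qn+a)\to\gamma(a)$ for every positive multiple $q$ of $s$ and every $a\in\Z$. Then for each fixed $Q\geq s$,
\[
\lim_{N\to\infty}\E_{n\in[1,N]}F(n)\Lambda_Q(n)=\frac{1}{\varphi(s)}\sum_{a\in(\Z/s\Z)^\times}\gamma(a).
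\]
If each limit in the hypothesis is uniform over a family of sequences with $|F|\leq1$, then so is the conclusion.
\end{lem}

\begin{proof}
Since $\Lambda_Q$ is periodic, the hypothesis allows us to replace $F$ by $\gamma$. The mean of $\gamma\rho_q$ vanishes unless $q\mid s$. Now apply \eqref{sum-rho}.
\end{proof}

\section{Unconditional results}

The main result of this section says that a sequence of polynomial complexity hardly sees the large moduli in $\Lambda_y$ and $\nu_y$.

\begin{prop}\label{descent}
Let $F$ have complexity exponent $C$, and let $I$ be an interval of $N$ integers. If $Q$ and $y$ are integers with $2\leq Q\leq y\leq\frac12\log N$, then
\[
\big|\E_{n\in I}F(n)(\Lambda_y-\Lambda_Q)(n)\big|+\big|\E_{n\in I}F(n)(\nu_y-\Lambda_Q)(n)\big|\ll_CQ^{-1/4}.
\]
\end{prop}

We first deduce Theorem \ref{mainC}. The proposition is proved in the two subsections after that.

\subsection{Admissible covers}

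\begin{proof}[Proof of Theorem \ref{mainC}]
(1) Let $\lambda$ be the invariant measure, and let $C$ be as in \eqref{spanning}. By minimality, $\lambda(U)>0$. Choose a $1$-Lipschitz function $f:X\to[0,1]$ which vanishes outside $U$ and has $\int f\,d\lambda=4\eta>0$. Fix $Q\geq 2$ so large that the bound in Proposition \ref{descent} is at most $\eta$.

Let $N$ be a large integer, and put
\[
w=\lfloor\tfrac12\log N\rfloor,\qquad k=\lceil (C+1)\eta^{-1}\log N\rceil,\qquad E=\{n\in[1,N]:(n,P(k))=1\}.
\]

\noindent\textbf{Claim.} If $N$ is large enough, then for every $x\in X$ at least $\eta|E|$ elements $n\in E$ satisfy $f(T^nx)\geq\eta$.

\begin{proof}[Proof of Claim]
All $o(1)$ terms are uniform in $x$ as $N\to\infty$. By total unique ergodicity and Lemma \ref{fixedQ} with $s=1$, we have $\E_{n\in[1,N]}f(T^nx)\Lambda_Q(n)=4\eta+o(1)$. Hence Proposition \ref{descent} gives
\[
\E_{n\in[1,N]}f(T^nx)\nu_w(n)\geq3\eta-o(1).
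\]
The function $\nu_w$ is nonnegative, with mean $1$ and period $P(w)\leq N^{7/10}$. So $\E_{n\in[1,N]}\nu_w(n)=1+o(1)$, and for large $N$,
\[
\frac1N\sum_{n\in[1,N]\setminus E}\nu_w(n)\leq\frac1N\sum_{w<p\leq k}\ \sum_{1\leq m\leq N/p}\nu_w(m)\leq\sum_{w<p\leq k}\frac2p=o(1).
\]
The last step follows from Mertens' theorem, since $k/w$ is bounded. As $\nu_w$ is a positive constant on $E$, the average of $f(T^nx)$ over $n\in E$ is at least $3\eta-o(1)\geq2\eta$. The Claim follows because $f\leq1$.
\end{proof}

Fix such an $N>1/\eta$. Choose $h_1,\ldots,h_k$ independently and uniformly from $E$. For each $x'\in X_N$, the probability that $f(T^{h_i}x')<\eta$ for all $i$ is at most $(1-\eta)^k\leq N^{-C-1}$. Since $|X_N|\leq N^C$, there is a choice of $\HH=\{h_1,\ldots,h_k\}$ such that each $x'\in X_N$ has $f(T^hx')\geq\eta$ for some $h\in\HH$. By \eqref{spanning}, each $x\in X$ has $f(T^hx)\geq\eta-1/N>0$ for some $h\in\HH$. Thus $X=\bigcup_{h\in\HH}T^{-h}U$.

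The set $\HH$ misses the class $0$ modulo every prime $p\leq k$, and it has fewer than $p$ elements when $p>k$. So it is admissible.

(2) We argue as in \cite{HSXY}. Given $U$, take $\HH$ from (1), and take $n$ with $n+\HH\subset\PP$. For any $x$, the point $T^nx$ lies in $T^{-h}U$ for some $h\in\HH$. Then $T^px\in U$ for the prime $p=n+h$.

Finally, on a compact quotient of $SL_2(\R)$, every time-$t$ map of the horocycle flow with $t\neq0$ is uniquely ergodic with respect to the Haar measure \cite{Fu,DS}, and hence minimal. The time-one map has polynomial complexity by \eqref{net}.
\end{proof}

\subsection{A moment estimate}
For $c\in\CC^H$ and $q\in\N$, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{parseval}
\sum_{a\in\Z/q\Z}|\widehat c(a/q)|^2=\frac{q}{H^2}\sum_{b\in\Z/q\Z}\Big|\sum_{h\equiv b\ (q)}c_h\Big|^2\leq\Big(1+\frac qH\Big)|c|_2^2.
\end{equation}
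We also need the following form of the basic inequality of Montgomery and Vaughan \cite{MV}. Its proof is short, so we include it.

\begin{lem}\label{MVlemma}
Let $q_1,\ldots,q_m$ be squarefree, with least common multiple $[q_1,\ldots,q_m]$. Suppose that no prime divides exactly one of them. Let $f_i$ be a function on $\Z/q_i\Z$, and let $z$ be uniformly distributed modulo a common multiple of the $q_i$. Then
\[
\E\prod_{i=1}^m|f_i(z)|\leq\frac{1}{[q_1,\ldots,q_m]}\prod_{i=1}^mq_i^{1/2}\|f_i(z)\|_2.
\]
\end{lem}

\begin{proof}
For $j\geq2$ functions $g_1,\ldots,g_j$ on $\Z/p\Z$ with the uniform measure,
\[
\E|g_1\cdots g_j|\leq p^{j/2-1}\|g_1\|_2\cdots\|g_j\|_2.
\]
Indeed, apply the Cauchy--Schwarz inequality to $g_1,g_2$, and the bound $\max|g_i|\leq p^{1/2}\|g_i\|_2$ to the others.

Now use induction on the number of primes dividing $q_1\cdots q_m$. If there is none, the assertion is trivial. Otherwise let $p$ be one of them. Fix $z$ modulo the other primes, and apply the last inequality in the variable $z\bmod p$ to those $f_i$ with $p\mid q_i$. Each such $f_i$ is replaced by its $L^2$ norm in this variable, which is a function on $\Z/(q_i/p)\Z$ with the same $L^2$ norm as $f_i$. The induction hypothesis finishes the proof.
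\end{proof}

\begin{lem}\label{moment}
Let $r\in\N$, $y\geq2$ and $1\leq Q\leq H$. Let $\mathcal Q$ be a set of divisors of $P(y)$, all larger than $Q$, and put $g=\sum_{q\in\mathcal Q}\rho_q$. If $z$ is uniformly distributed modulo $P(y)$, then for all $c\in\CC^H$,
\[
\|\langle c,g(z+\cdot)\rangle\|_{2r}\ll_r|c|_2\,Q^{-1/2}(\log 2y)^{9^r}.
\]
\end{lem}

\begin{proof}
For $q\in\mathcal Q$, put
\[
f_q(z)=\langle c,\rho_q(z+\cdot)\rangle=\frac{\mu(q)}{\varphi(q)}\sum_{a\in(\Z/q\Z)^\times}\widehat c(a/q)e(az/q).
\]
By \eqref{parseval},
\[
q\|f_q(z)\|_2^2\leq\frac{q^2}{\varphi(q)^2}\Big(\frac1q+\frac1H\Big)|c|_2^2\leq\frac{q^2}{\varphi(q)^2}\cdot\frac{2|c|_2^2}{Q}.
\]
Expand $\E|\sum_qf_q(z)|^{2r}$ as a sum over $q_1,\ldots,q_{2r}\in\mathcal Q$. If $p\mid q$, then $f_q$ has mean zero in the variable $z\bmod p$. So a term vanishes if some prime divides exactly one $q_i$. Applying Lemma \ref{MVlemma} to the other terms, we get
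\[
\E\Big|\sum_{q\in\mathcal Q}f_q(z)\Big|^{2r}\leq\Big(\frac{2|c|_2^2}{Q}\Big)^r\sum_{q_1,\ldots,q_{2r}\mid P(y)}\frac{1}{[q_1,\ldots,q_{2r}]}\prod_{i=1}^{2r}\frac{q_i}{\varphi(q_i)}.
\]
The last sum factors over the primes $p\leq y$. Since $p/(p-1)\leq2$, it is at most
\[
\prod_{p\leq y}\Big(1+\frac{3^{2r}}{p}\Big)\ll_r(\log 2y)^{9^r}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{descent}}

\begin{proof}[Proof of Proposition \ref{descent}]
We first treat a single range of moduli.

\medskip
\noindent\textbf{Claim.} Let $Q_1,Q_2$ be integers with $2\leq Q_1\leq Q_2\leq\min(2Q_1,\frac12\log N)$. If $g=\Lambda_{Q_2}-\Lambda_{Q_1}$ or $g=\nu_{Q_2}-\Lambda_{Q_1}$, then $|\E_{n\in I}F(n)g(n)|\ll_CQ_1^{-1/4}$.

\begin{proof}[Proof of Claim]
In both cases $|g|\leq3Q_1$, and $g$ is the sum of $\rho_q$ over a set of divisors $q>Q_1$ of $P(Q_2)$. Take $H=Q_1^2$ and $r=\lceil8C\rceil$. The function
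\[
n\mapsto\max_{c\in\D_H}|\langle c,g(n+\cdot)\rangle|
\]
is nonnegative and has period $P(Q_2)\leq N$. Its average over $I$ is therefore at most twice its average over a period. By \eqref{eq-union} and Lemma \ref{moment}, the latter is
\[
\ll_C Q_1^{C/r}\,Q_1^{-1/2}(\log4Q_1)^{9^r}\ll_CQ_1^{-1/4}.
\]
The other two terms in \eqref{eq-blocks} add up to $3/Q_1+6Q_1^3/N$. This is $O(1/Q_1)$, because $N\geq e^{2Q_1}$.
\end{proof}

Now split $(Q,y]$ into the ranges $(2^jQ,\min(2^{j+1}Q,y)]$ with $j\geq0$ and $2^jQ<y$. The Claim gives
\[
\big|\E_{n\in I}F(n)(\Lambda_y-\Lambda_Q)(n)\big|\ll_C\sum_{j\geq0}(2^jQ)^{-1/4}\ll Q^{-1/4}.
\]
With $Q_1=Q_2=y$, it also gives $|\E_{n\in I}F(n)(\nu_y-\Lambda_y)(n)|\ll_Cy^{-1/4}\leq Q^{-1/4}$. The proposition follows.
\end{proof}

\section{Conditional results}

Throughout this section we assume Conjecture \ref{HL}. Put $\theta(n)=1_{\PP}(n)\log n$ for $n\geq1$. Theorems \ref{mainA} and \ref{mainB} will both follow from the next statement, which involves no ergodicity assumption.

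\begin{thm}\label{PNT}
Let $F$ have complexity exponent $C$. For all integers $N,Q$ with $2\leq Q\leq(\log N)^{1/11}$,
\[
\E_{n\in[1,N]}F(n)\theta(n)=\E_{n\in[1,N]}F(n)\Lambda_Q(n)+O_C(Q^{-1/4}).
\]
\end{thm}

We first compare short blocks of primes with a random model. We then use the model to replace $\theta$ by $\Lambda_R$, where $R$ is a small power of $\log N$. Finally Proposition \ref{descent} lowers $R$ to $Q$.

In the next two subsections all implied constants may depend on $C$, and $N$ is an integer which is large in terms of $C$. We fix
\begin{equation}\label{parameters}
r=\lceil80C\rceil,\quad L=\log N,\quad H=\lfloor L^2\rfloor,\quad R=\lfloor H^{1/20}\rfloor,\quad y=H^{4r}.
\end{equation}
Note that $\nu_y\ll\log H$. In particular, $\nu_y\leq L$.

\subsection{A random model for short blocks}
Let $n$ be a uniformly distributed integer in $(N,2N]$. Define a random vector $V\in\R^H$ by
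\[
V_h=1_{\PP}(n+h)\log n,\qquad1\leq h\leq H.
\]
Then $V_h=\theta(n+h)+O(H/N)$.

We compare $V$ with a version of the Cram\'er--Granville model \cite{Gr} in which the sifted residue classes are random, as in \cite{BFT}. Let $z$ be uniformly distributed modulo $P(y)$, and let $t$ be uniformly distributed in the real interval $[N,2N]$, independently of $z$. Given $z$ and $t$, let $W_1,\ldots,W_H$ be independent, with
\[
W_h=\begin{cases}\log t&\text{with probability }\nu_y(z+h)/\log t,\\ 0&\text{otherwise.}\end{cases}
\]
Put $\xi_h=W_h-\nu_y(z+h)$. Given $z$ and $t$, the $\xi_h$ are independent and have mean zero.

\begin{lem}\label{comparison}
Let $b\in\CC^H$ with $|b|_2\leq2$, and let $1\leq j\leq r$. Then
\[
\E|\langle b,V\rangle|^{2j}=\E|\langle b,W\rangle|^{2j}+O(H^{-3r}).
\]
\end{lem}

\begin{proof}
Put $m=2j$. We have $\frac1H\sum_h|b_h|\leq2$. So, after expanding both sides, it suffices to show that
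\begin{equation}\label{monomials}
\E\,V_{h_1}\cdots V_{h_m}=\E\,W_{h_1}\cdots W_{h_m}+O(H^{-3r})
\end{equation}
for all $h_1,\ldots,h_m\in[1,H]$. Let $\HH=\{h_1,\ldots,h_m\}$ and $k=|\HH|$. Since $H\leq(\log x)^2$ for $x\geq N$, Conjecture \ref{HL} with $A=8r$ and partial summation give
\[
\E\,V_{h_1}\cdots V_{h_m}=\Sing(\HH)\,\E(\log t)^{m-k}+O(L^{m-8r}).
\]
The error term is $O(H^{-3r})$.

In the model, the conditional expectation of $W_h^i$ is $\nu_y(z+h)(\log t)^{i-1}$ for $i\geq1$. Hence
\[
\E\,W_{h_1}\cdots W_{h_m}=\Sing_y(\HH)\,\E(\log t)^{m-k},
\]
where, by the Chinese remainder theorem,
\[
\Sing_y(\HH)=\E\prod_{h\in\HH}\nu_y(z+h)=\prod_{p\leq y}\Big(1-\frac{v_p(\HH)}{p}\Big)\Big(1-\frac1p\Big)^{-k}\leq L^k.
\]
For $p>y$ we have $v_p(\HH)=k$, so the factor of $\Sing(\HH)$ at $p$ is $1+O(p^{-2})$. Thus $\Sing(\HH)=\Sing_y(\HH)(1+O(1/y))$. The two main terms therefore differ by $O(L^m/y)=O(H^{-3r})$, which proves \eqref{monomials}.
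\end{proof}

\begin{lem}\label{noise}
If $|b|_2\leq2$ and $|b|_\infty\leq2R^2$, then $\|\langle b,\xi\rangle\|_{2r}\ll H^{-1/5}$.
\end{lem}

\begin{proof}
Condition on $z$ and $t$. For $2\leq i\leq2r$ we have $\E|\xi_h|^i\leq2^i\,\E W_h^i\ll L^{i-1}\log H$. Since $LR^2\ll(HL)^{1/2}$, it follows that
\[
\sum_{h=1}^H|b_h|^i\,\E|\xi_h|^i\ll(LR^2)^{i-2}HL\log H\ll(HL\log H)^{i/2}.
\]
In the expansion of $\E|\sum_hb_h\xi_h|^{2r}$, a term vanishes if some index occurs exactly once. Group the other terms according to which of the $2r$ indices coincide. The last bound shows that each group contributes $O((HL\log H)^r)$. This holds uniformly in $z$ and $t$, so
\[
\|\langle b,\xi\rangle\|_{2r}\ll\Big(\frac{L\log H}{H}\Big)^{1/2}\ll H^{-1/5}.\qedhere
\]
\end{proof}

\subsection{Replacing the primes by a periodic model}
Let $\F\subset\R/\Z$ be the set of reduced fractions $a/q$ with $q\leq R$ squarefree. For a reduced fraction $\alpha=a/q$, put $\kappa(\alpha)=\mu(q)/\varphi(q)$. Then $|\F|\leq R^2$, and
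\[
\Lambda_R(m)=\sum_{\alpha\in\F}\kappa(\alpha)e(\alpha m).
\]
Let $\Delta(\beta)=\frac1H\sum_{h=1}^He(\beta h)$. If $a/q$ and $a'/q'$ are distinct modulo $1$, then summing the geometric series gives
\begin{equation}\label{geometric}
|\Delta(a'/q'-a/q)|\leq qq'/H.
\end{equation}

The next lemma says that a typical block of primes reveals the value of $e(\alpha n)$.

\begin{lem}\label{phases}
For every $\alpha\in\F$, we have $\|\widehat V(-\alpha)-\kappa(\alpha)e(\alpha n)\|_2\ll H^{-1/5}$.
\end{lem}

\begin{proof}
The denominator of $\alpha$ is at most $L$. So the Siegel--Walfisz theorem gives
\[
\E\,V_he(-\alpha(n+h))=\kappa(\alpha)+O(1/H)
\]
for each $h\in[1,H]$. Expanding the square and applying Lemma \ref{comparison} with $b_h=e(-\alpha h)$, we obtain
\begin{equation}\label{expand}
\E\big|\widehat V(-\alpha)-\kappa(\alpha)e(\alpha n)\big|^2=\E|\widehat W(-\alpha)|^2-\kappa(\alpha)^2+O(1/H).
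\end{equation}
By the definition of $\nu_y$,
\[
\widehat W(-\alpha)=\langle b,\xi\rangle+\sum_{q'\mid P(y)}\ \sum_{a'\in(\Z/q'\Z)^\times}\kappa(a'/q')\Delta(a'/q'-\alpha)e(a'z/q').
\]
The terms on the right are pairwise orthogonal random variables. Thus Lemma \ref{noise} gives
\[
\E|\widehat W(-\alpha)|^2=\sum_{q'\mid P(y)}\frac{1}{\varphi(q')^2}\sum_{a'\in(\Z/q'\Z)^\times}|\Delta(a'/q'-\alpha)|^2+O(H^{-2/5}).
\]
The term $a'/q'=\alpha$ contributes $\kappa(\alpha)^2$. By \eqref{geometric}, the other terms with $q'\leq H^{1/2}$ contribute at most
\[
\frac{R^2}{H}\sum_{q'\mid P(y)}\frac{1}{\varphi(q')}\ll\frac{R^2\log y}{H}.
\]
For $q'>H^{1/2}$, apply \eqref{parseval} to $b$. It bounds the inner sum by $1+q'/H\leq2q'H^{-1/2}$. These terms therefore contribute at most
\[
2H^{-1/2}\prod_{p\leq y}\Big(1+\frac{p}{(p-1)^2}\Big)\ll H^{-1/2}\log y.
\]
Hence $\E|\widehat W(-\alpha)|^2=\kappa(\alpha)^2+O(H^{-2/5})$, and the lemma follows from \eqref{expand}.
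\end{proof}

\begin{prop}\label{top}
If $F$ has complexity exponent $C$, then
\[
\big|\E_{n\in(N,2N]}F(n)(\theta-\Lambda_R)(n)\big|\ll R^{-1/4}.
\]
\end{prop}

\begin{proof}
We have $|\theta-\Lambda_R|\ll L$ on $(N,2N+H]$. So \eqref{eq-blocks} bounds the left side by
\begin{equation}\label{goal}
\E\max_{c\in\D_H}|\langle c,V-\Lambda_R(n+\cdot)\rangle|+O(H^{-1/2}).
\end{equation}
For $c\in\D_H$, remove the frequencies in $\F$ by setting
\[
c^\flat_h=c_h-\sum_{\alpha\in\F}\widehat c(\alpha)e(-\alpha h).
\]
Then
\[
\langle c,V-\Lambda_R(n+\cdot)\rangle=\langle c^\flat,V\rangle+\sum_{\alpha\in\F}\widehat c(\alpha)\big(\widehat V(-\alpha)-\kappa(\alpha)e(\alpha n)\big).
\]
Since $|\widehat c(\alpha)|\leq1$, the last sum is bounded by $\sum_{\alpha\in\F}|\widehat V(-\alpha)-\kappa(\alpha)e(\alpha n)|$, which does not depend on $c$. By Lemma \ref{phases}, its expectation is $O(R^2H^{-1/5})=O(H^{-1/10})$. Thus \eqref{goal} is at most
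\begin{equation}\label{goal2}
\E\max_{c\in\D_H}|\langle c^\flat,V\rangle|+O(H^{-1/10}).
\end{equation}

\noindent\textbf{Claim.} For each $c\in\D_H$, we have $\|\langle c^\flat,V\rangle\|_{2r}\ll R^{-3/8}$.

\begin{proof}[Proof of Claim]
Write $b=c^\flat$. Clearly $|b|_\infty\leq1+R^2\leq2R^2$. Expanding the square and using \eqref{geometric}, we get
\[
|b|_2^2=|c|_2^2-\sum_{\alpha\in\F}|\widehat c(\alpha)|^2+O(R^6/H).
\]
So $|b|_2\leq2$ for large $N$. Also by \eqref{geometric}, for every $\beta\in\F$,
\begin{equation}\label{small-coefficients}
|\widehat b(\beta)|=\Big|\sum_{\alpha\in\F\setminus\{\beta\}}\widehat c(\alpha)\Delta(\beta-\alpha)\Big|\leq R^4/H.
\end{equation}
Now decompose
\[
\langle b,W\rangle=\langle b,\xi\rangle+\langle b,(\nu_y-\Lambda_R)(z+\cdot)\rangle+\sum_{\beta\in\F}\kappa(\beta)\widehat b(\beta)e(\beta z).
\]
We estimate the three terms in $L^{2r}$. The first is $O(H^{-1/5})$ by Lemma \ref{noise}. The second is $O(R^{-1/2}(\log H)^{9^r})$ by Lemma \ref{moment}. The third is at most $R^6/H$ by \eqref{small-coefficients}. Hence $\|\langle b,W\rangle\|_{2r}\ll R^{-3/8}$. By Lemma \ref{comparison}, the same bound holds with $V$ in place of $W$.
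\end{proof}

Since $H\leq(2R)^{20}$ and $r\geq80C$, we have $H^{C/(2r)}\leq(2R)^{1/8}$. The Claim and \eqref{eq-union} now show that \eqref{goal2} is $O(R^{-1/4})$.
\end{proof}

\subsection{Proof of Theorem \ref{PNT}}

\begin{proof}[Proof of Theorem \ref{PNT}]
We may assume that $N$ is large in terms of $C$. Let $M$ be an integer with $N^{1/2}\leq M\leq N$, and define $R$ by \eqref{parameters} with $M$ in place of $N$. Then $R\sim(\log M)^{1/10}$, so $Q\leq R\leq\frac12\log M$. Propositions \ref{top} and \ref{descent} give
\[
\Big|\sum_{M<n\leq2M}F(n)(\theta-\Lambda_Q)(n)\Big|\ll_CMQ^{-1/4}.
\]
Sum this over the values $M=\lfloor N/2^j\rfloor$, $j\geq1$, which are at least $N^{1/2}$. The intervals $(M,2M]$ are disjoint, and they cover all but $O(N^{1/2})$ integers of $[1,N]$. Each remaining integer contributes $O(\log N)$. The theorem follows.
\end{proof}

\subsection{Proofs of Theorems \ref{mainA} and \ref{mainB}}
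By the prime number theorem,
\[
\sum_{p\leq N}\Big|\frac{1}{\pi(N)}-\frac{\log p}{N}\Big|\longrightarrow0.
\]
So Theorem \ref{PNT} shows that for every fixed $Q\geq2$,
\begin{equation}\label{final}
\limsup_{N\to\infty}\ \sup_F\Big|\frac{1}{\pi(N)}\sum_{p\leq N}F(p)-\E_{n\in[1,N]}F(n)\Lambda_Q(n)\Big|\ll_CQ^{-1/4},
\end{equation}
where the supremum is over all sequences with complexity exponent $C$.

\begin{proof}[Proof of Theorem \ref{mainA}]
First let $f$ be $1$-Lipschitz and compactly supported, with $|f|\leq1$. By Lemma \ref{unip-complexity}, $F(n)=f(u^nx)$ has complexity exponent $C$ for some $C$. By Lemma \ref{components}, $F$ satisfies the hypothesis of Lemma \ref{fixedQ} with $\gamma(a)=\int f\,d\lambda_a$. Thus for every $Q\geq s$,
\[
\lim_{N\to\infty}\E_{n\in[1,N]}F(n)\Lambda_Q(n)=\frac{1}{\varphi(s)}\sum_{j\in(\Z/s\Z)^\times}\int f\,d\lambda_j.
\]
Letting $Q\to\infty$ in \eqref{final} proves the theorem for this $f$.

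Scalar multiples of such functions are uniformly dense in $C_c(X)$, so the formula holds on $C_c(X)$. Both sides are given by probability measures, so it extends to all bounded continuous functions.

If the orbit of $x$ is dense, then $Y=X$ is connected and $s=1$. In this case the group $J$ of Theorem \ref{Ratner} has the same dimension as $G$. So $J=G$, and $\lambda$ is the Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By uniform approximation and scaling, we may assume that $f$ is $1$-Lipschitz and $|f|\leq1$. The sequences $n\mapsto f(T^nx)$, $x\in X$, then have a common complexity exponent. Each $T^q$ is uniquely ergodic with measure $\lambda$, so $\E_{n\in[1,N]}f(T^{qn+a}x)\to\int f\,d\lambda$ uniformly in $x$. Apply Lemma \ref{fixedQ} with $s=1$, and let $Q\to\infty$ in \eqref{final}.
\end{proof}

\appendix
\section{Unipotent orbits along arithmetic progressions}\label{app}

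\begin{proof}[Proof of Lemma \ref{components}]
Let $J$ be as in Theorem \ref{Ratner}, with identity component $J^\circ$. The orbit $Y=Jx$ is closed, so it is an embedded submanifold of $X$, and its connected components are the $J^\circ$-orbits in $Y$. There are countably many of them and $J$ permutes them transitively. So they have the same positive measure, and their number $s$ is finite. Since the $u$-orbit of $x$ is dense in $Y$, the element $u$ permutes the components cyclically. This gives the labelling $Y_j=u^jY_0$, and shows that the $u^s$-orbit of $x$ is dense in $Y_0$.

Let $q$ be a positive multiple of $s$. Apply Theorem \ref{Ratner} to $u^q$. We obtain a closed subgroup $J'$, a closed orbit $Y'=J'x\subset Y_0$, and a $J'$-invariant probability measure $\lambda'$ on $Y'$ for which $(u^{qn}x)_{n\geq1}$ is equidistributed. We have
\[
Y_0=\bigcup_{0\leq i<q/s}u^{is}Y'.
\]
Hence $\dim Y'=\dim Y_0$, so $Y'$ is open and closed in $Y_0$. As $Y_0$ is connected, $Y'=Y_0$.

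The stabilizer of $x$ in $G$ is discrete. Therefore the derivative of $g\mapsto gx$ at the identity is an isomorphism from the Lie algebra of $G$ to the tangent space of $X$ at $x$. It sends the Lie algebras of both $J$ and $J'$ onto the tangent space of $Y_0$ at $x$. So $J$ and $J'$ have the same identity component. Thus $\lambda'$ and $\lambda_0$ are $J^\circ$-invariant probability measures on the single orbit $Y_0=J^\circ x$, and they coincide. Finally, translation by $u^a$ carries $\lambda_0$ to $\lambda_a$, which proves the lemma.
\end{proof}

\end{document}
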